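\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\title[A Numerical Characterization]{A Numerical Characterization of Hyperelliptic Abelian Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The slope of a family of Abelian functions with polynomial moduli is the weight of its discriminant divided by the sum of the weights of the Abelian variables. We show that this number alone can force the family to come from curves. A Lefschetz family of principally polarized Abelian varieties of dimension $g\ge3$ has slope at most $8+4/g$. If its slope exceeds $8+8/(2^g-2)$, or $9$ when $g=3$, then its general member is a hyperelliptic Jacobian. The trigonal curves of types $(3,4)$, $(3,5)$ and $(3,7)$ lie exactly at this threshold. The proof rests on a form of Mumford's criterion for hyperelliptic Jacobians which, for Picard number one and large $g$, asks for the vanishing of fewer than one sixth of the even theta constants.
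\end{abstract}

\maketitle

\section*{Introduction}

The constructive theory of Abelian functions works with families whose moduli enter as free polynomial parameters. The standard examples come from the plane curves $y^r=x^s+\cdots$, with $r,s$ coprime, for which much of the theory of elliptic functions has been recovered; see Buchstaber, Enolskii and Leykin \cite{bel99} and Nakayashiki \cite{na10}. The first non-hyperelliptic case, the $(3,4)$-curve, was worked out by Eilbeck, Enolski, Matsutani, \^Onishi and Previato \cite{eemop}. In all this work the curve is given first. Here we start from a family of Abelian varieties, and ask what the weights of its variables say about it.

In genus one, the variable $u$ has weight $1$ and the discriminant has weight $12$. The two are linked by Jacobi's formula
\[
g_2^3-27g_3^2=16\,(\pi/\omega)^{12}\,(\theta_2\theta_3\theta_4)^8,
\]
where $\omega$ is a period. For the $(3,4)$-curve the Abelian variables have weights $5,2,1$ and the discriminant has weight $72$. As observed in \cite{eemop}, these numbers fix the weight $72/8-8/2=5$ of the $\sigma$-function. We call the ratio
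\[
\rho=\frac{\text{weight of the discriminant}}{\text{sum of the weights of }u_1,\dots,u_g}
\]
the \emph{slope} of the family. It is $12$ for elliptic curves, $8+4/g$ for hyperelliptic curves of genus $g$, and $9$ for the $(3,4)$-curve. For a family over a complete curve, the slope is the number of degenerate fibres divided by the degree of the Hodge bundle.

We consider \emph{Lefschetz families} (Definition \ref{D:lef}). These degenerate in the way that the Jacobians in a Lefschetz pencil do, but their members are arbitrary principally polarized Abelian varieties. Put
\begin{equation}\label{E:rho}
\rho_3=9,\qquad \rho_g=8+\frac{8}{2^g-2}\quad(g\ge4).
\end{equation}
Theorem \ref{T:gap} states that every Lefschetz family of dimension $g\ge3$ has $\rho\le 8+4/g$, and that
\[
\rho>\rho_g\quad\Longrightarrow\quad\text{the general member is a hyperelliptic Jacobian.}
\]
Thus one numerical inequality produces a curve. The threshold is attained by trigonal curves when $g=3,4,6$. In particular, no non-hyperelliptic Lefschetz family of any dimension $g\ge3$ has larger slope than the $(3,4)$-curve.

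The curve comes from Theorem \ref{T:van}, which concerns a single Abelian variety. Label the theta characteristics in the classical way by subsets $T$ of a set with $2g+2$ elements. Mumford \cite[Ch.~IIIa, Th.~9.1]{mu84} characterized hyperelliptic Jacobians by the pattern of their vanishing theta constants. Poor \cite{po94} showed that for an indecomposable variety it suffices that $\theta_T(0)=0$ whenever $|T|\ne g+1$. For large $g$ this is a condition on almost all characteristics. We prove that, for Picard number one, it suffices that
\[
\theta_T(0)=0\quad\text{whenever}\quad \big|\,|T|-(g+1)\,\big|>\sqrt{g+1}.
\]
The proportion of even characteristics involved tends to $0.157\ldots$ as $g$ grows.

For families of \emph{curves}, the bound $8+4/g$ is due to Cornalba and Harris \cite{ch88} and Xiao \cite{xi87}. Lu and Zuo \cite{lz18} lowered it to $8$ for non-hyperelliptic curves of genus at least $16$. Those proofs use the canonical map of the curve, which is not available here. For arbitrary Abelian varieties the bound is $12$, by work of Weissauer \cite{we86}; see \cite{gr09} for the related questions on base loci of modular forms. Products of theta constants have long been used to estimate slopes, for instance by Mumford \cite{mu83} and Salvati Manni \cite{sm00}, and our upper bound is obtained in that way. The main work lies in passing from a large slope to a curve. It starts from the relation between second order theta functions and spinors, which van Geemen \cite{vg88} used for hyperelliptic curves. We apply the theory of instability of Kempf, Kirwan and Ness to a general point of the Kummer variety, regarded as a spinor. This yields a trisecant, to which Krichever's theorem \cite{kr10} applies. A different characterization of hyperelliptic Jacobians, by the dimension of the singular locus of the theta divisor, was recently proved by Huang and Jiang \cite{hj26} and by Meng and Popa \cite{mp26}. We do not use it.

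Some questions remain. We have not proved Theorem \ref{T:gap} for arbitrary families of indecomposable Abelian varieties; the Lefschetz hypothesis is essential to our argument. We do not know whether the Picard number can be left unrestricted in Theorem \ref{T:van} when the variety is indecomposable. Nor do we know the best threshold for $g=5$ or $g\ge7$.

Section \ref{S:fam} introduces Lefschetz families, and Section \ref{S:theta} relates their slopes to theta constants. In Section \ref{S:spin} we prove an inequality for spinors. Section \ref{S:grass} treats equivariant maps from an Abelian variety to isotropic Grassmannians. The two main theorems are proved in Sections \ref{S:first} and \ref{S:second}, and the extremal trigonal curves are discussed in Section \ref{S:trig}. Appendix A contains a lemma on Jacobians. We work over $\C$, and $g\ge3$ throughout.

\tableofcontents

\section{Lefschetz families and their slopes}\label{S:fam}

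Let $X$ be a smooth connected variety and $D\subset X$ a non-zero reduced divisor. Consider a family of principally polarized Abelian varieties of dimension $g$ over $X\setminus D$, together with a vector bundle $E$ on $X$ extending its bundle of invariant differentials. Let $\lambda=\det E$, and let $\Gamma\subset\mathrm{Sp}(2g,\Z)$ be the monodromy group.

\begin{definition}\label{D:lef}
The family is a \emph{Lefschetz family} if the following conditions hold.
\begin{enumerate}
\item[L1.] Near a general point of each component of $D$, with local equation $t=0$, there is a symplectic basis of cycles for which the normalized period matrix is
\[
\tau=\frac{\log t}{2\pi i}\,\mathrm{diag}(1,0,\dots,0)+\tau_0 .
\]
Here $\tau_0$ is holomorphic across $t=0$, and its lower right block of size $g-1$ has positive definite imaginary part. The normalized differentials extend to a frame of $E$.
\item[L2.] The local monodromies around $D$ generate $\Gamma$ and are all conjugate in $\Gamma$.
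\item[L3.] The group $\Gamma$ fixes no point of order two on a fibre.
\end{enumerate}
\end{definition}

The first cycle of the basis in L1 is the \emph{vanishing cycle}, and the local monodromy is the transvection along it. Condition L1 describes the Jacobian of a curve acquiring one non-separating node \cite[Ch.~III]{fa73}. Condition L2 is automatic if $X$ is simply connected and $D$ is irreducible. When $X$ is a projective space it passes to a general line, by Zariski's theorem.

\begin{definition}\label{D:slope}
We define the \emph{slope} $\rho=\deg D/\deg\lambda$ in two situations.
\begin{enumerate}
\item[(a)] $X$ is a complete curve, and the degrees have their usual meaning.
\item[(b)] $X$ is an affine space whose coordinates have positive weights, and the action of $\C^*$ lifts to the family. The divisor $D$ is defined by a weighted homogeneous polynomial, also written $D$, of weight $\deg D$. The bundle $E$ has a frame $du_1,\dots,du_g$ such that the periods of $du_j$ are homogeneous of degree $-w_j$ in the moduli. We put $\deg\lambda=w_1+\dots+w_g$.
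\end{enumerate}
\end{definition}

The proof of Theorem \ref{T:gap} will show that $\deg\lambda>0$.

Let $A$ be a fibre, and identify $H_1(A,\Z/2)$ with the group $A[2]$ of half-periods. Write $\overline\Gamma$ for the image of $\Gamma$ in $\mathrm{Sp}(2g,\F_2)$, and $\Delta\subset A[2]$ for the set of vanishing cycles modulo two.

\begin{lemma}\label{L:irr}
For a Lefschetz family, $\Delta$ is a single orbit of $\overline\Gamma$, and $\overline\Gamma$ acts irreducibly on $A[2]$. A very general fibre has Picard number one.
\end{lemma}

\begin{proof}
By L2 the vanishing cycles form one orbit up to sign. A vector orthogonal to $\Delta$ is fixed by $\overline\Gamma$, so $\Delta$ spans $A[2]$ by L3. A non-zero invariant subspace is therefore not orthogonal to some $v\in\Delta$. It then contains $v$, and hence all of $\Delta$.

The N\'eron--Severi group of a very general fibre is preserved by $\Gamma$, which acts on it through a finite group. The generators of $\Gamma$ are unipotent, so this action is trivial. A N\'eron--Severi class thus gives an endomorphism of $H_1(A,\mathbb{Q})$ commuting with $\Gamma$. Every vanishing cycle is an eigenvector of this endomorphism, and the eigenvalues agree by L2. The vanishing cycles span $H_1(A,\mathbb Q)$, so the endomorphism is scalar.
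\end{proof}

\section{Theta constants and the Kummer map}\label{S:theta}

Let $A=\C^g/(\Z^g+\tau\Z^g)$, with theta divisor $\Theta$. To $v=(v',v'')\in\F_2^{2g}$ we attach the half-period $\eta_v=\frac12(\tau v'+v'')$. Put $q(v)=v'\cdot v''$. We identify a characteristic $m\in\F_2^{2g}$ with the quadratic form
\[
q_m(v)=q(m+v)+q(m),\qquad\text{and write}\qquad \chi_m(v)=(-1)^{q_m(v)} .
\]
This identification is compatible with changes of symplectic basis. For this and the other classical facts used in this section, see \cite{ig72}.

Let $V=\C^{2^g}$, with coordinates indexed by $s\in\F_2^g$ and with its standard Hermitian product $\langle\ ,\ \rangle$. The second order theta functions
\[
K(z)_s=\sum_{k\in\Z^g+s/2}\exp\big(2\pi i\,{}^tk\tau k+4\pi i\,{}^tkz\big)
\]
define the Kummer map $K:A\to\PP(V)$, with $K^*\mathcal O(1)=\mathcal O(2\Theta)$. Define real orthogonal operators $W_v$ on $V$ by
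\[
(W_vx)_s=(-1)^{v''\cdot s}\,x_{s+v'} .
\]
They satisfy $W_vW_w=\pm W_{v+w}$ and $W_v^2=(-1)^{q(v)}$. Two of them commute or anticommute according as $v$ and $w$ are orthogonal or not. So $H_v=i^{q(v)}W_v$, with $q(v)\in\{0,1\}$, is a Hermitian involution. Finally put $Q_m(x,y)={}^tx\,W_m\,y$. This form is alternating when $m$ is odd. The transformation law and the addition formula read
\begin{align}
K(z+\eta_v)&=H_vK(z)\quad\text{in }\PP(V),\label{E:equiv}\\
Q_m\big(K(z),K(w)\big)&=\theta[m](z+w)\,\theta[m](z-w).\label{E:add}
\end{align}

The next identity is familiar in quantum information theory, in connection with Bell sampling \cite{mo17}.

\begin{lemma}\label{L:bell}
For a unit vector $x\in V$, the numbers $p_x(m)=2^{-g}|Q_m(x,x)|^2$ form a probability distribution on the even characteristics. For every $v$,
\begin{equation}\label{E:bell}
\sum_m p_x(m)\,\chi_m(v)=\langle H_vx,x\rangle^2\ \ge 0 .
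\end{equation}
\end{lemma}

\begin{proof}
The trace of ${}^tW_mW_{m'}$ is $2^g$ if $m=m'$ and $0$ otherwise. Hence the forms $2^{-g/2}Q_m$ are an orthonormal basis of $(V\otimes V)^*$. The commutation rules give
\begin{equation}\label{E:eigen}
Q_m(H_vx,H_vy)=\chi_m(v)\,Q_m(x,y).
\end{equation}
Now compute the norm of $x\otimes x$, and its product with $H_vx\otimes H_vx$, in this basis.
\end{proof}

\begin{remark}\label{R:two}
Take $x$ proportional to $K(0)$. By (\ref{E:add}), $p_x$ is supported on the non-vanishing theta constants. Each $\chi_m$ takes the value $-1$, so (\ref{E:bell}) shows that at least two theta constants are non-zero.
\end{remark}

For a Lefschetz family and a characteristic $m$, put
\[
e(m)=\frac1{|\Delta|}\sum_{v\in\Delta}\chi_m(v).
\]

\begin{lemma}\label{L:prod}
Consider a Lefschetz family as in Definition \ref{D:slope}. If $\theta[m](0)$ does not vanish identically on it, then
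\[
\big(1-e(m)\big)\deg D\le 8\deg\lambda .
\]
\end{lemma}

\begin{proof}
Let $O$ be the orbit of $m$ under $\Gamma$, and let $dz_1,\dots,dz_g$ be the normalized differentials. By the transformation formula for theta constants,
\begin{equation}\label{E:F}
F=\prod_{m'\in O}\theta[m'](0)^8\;(dz_1\wedge\dots\wedge dz_g)^{\otimes4|O|}
\end{equation}
is a single-valued section of $\lambda^{4|O|}$ over $X\setminus D$. It is not zero, because its factors are analytic continuations of one another up to units.

Count the pairs $(m',v)\in O\times\Delta$ with $q_{m'}(v)=1$. Since $O$ and $\Delta$ are orbits, each $v\in\Delta$ occurs in exactly
\[
l=\tfrac12|O|\big(1-e(m)\big)
\]
of them. In the basis of L1 the vanishing cycle is $v=(0,(1,0,\dots,0))$, and $q_{m'}(v)$ is the first upper entry of $m'$. The theta series then shows that $\theta[m'](0)$ is bounded near $t=0$, and is $O(|t|^{1/8})$ if $q_{m'}(v)=1$. By the extension theorems of Riemann and Hartogs, $F$ is holomorphic on $X$ and vanishes to order at least $l$ along $D$.

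In case (a) this gives $l\deg D\le4|O|\deg\lambda$. In case (b), the coefficient of $F$ in the frame $du_j$ is $\det(\omega')^{-4|O|}\prod\theta[m'](0)^8$, where $\omega'$ is the first half of the period matrix. This is a weighted homogeneous entire function, hence a polynomial. It has weight $4|O|\deg\lambda$ and is divisible by $D^l$, so the same inequality follows.
\end{proof}

\section{Fundamental systems and spinors}\label{S:spin}

Put $N=g+1$ and $n=2N=2g+2$. The even subsets of $\{1,\dots,n\}$, taken modulo complements, form a symplectic space of dimension $2g$ over $\F_2$. The sum is symmetric difference and the pairing is $|I\cap J|\bmod2$. A \emph{fundamental system} on $A$ is a symplectic isomorphism of this space with $A[2]$. We fix one, and write $\eta_I$ and $H_I$ accordingly.

The characteristics are then the quadratic forms
\[
q_T(I)=\tfrac12|I|+|I\cap T|\pmod 2,\qquad |T|\equiv N\pmod2,
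\]
where $T$ is again taken modulo complements. We write $\theta_T$, $Q_T$, $\chi_T$ for the corresponding objects. Let $\epsilon_j=-1$ for $j\in T$ and $\epsilon_j=1$ otherwise, and put
\[
d_T=\epsilon_1+\dots+\epsilon_n=2(N-|T|).
\]
Then $\chi_T(I)=(-1)^{|I|/2}\prod_{j\in I}\epsilon_j$. The sum of $\chi_T(I)$ over all even $I$ is $\mathrm{Re}\prod(1+i\epsilon_j)=2^N\cos(\pi d_T/4)$. So $T$ is an even characteristic exactly when $8$ divides $d_T$. Newton's identities give
\begin{align}
2\sum_{|I|=2}\chi_T(I)&=n-d_T^2,\label{E:k2}\\
24\sum_{|I|=4}\chi_T(I)&=d_T^4-(6n-8)\,d_T^2+3n(n-2).\label{E:k4}
\end{align}

Let $e_1,\dots,e_n$ be an orthonormal basis of $\C^n$ for a symmetric bilinear form, so that $e_j^2=1$ in the Clifford algebra. The involutions $H_{\{j,n\}}$, $j<n$, anticommute in pairs. Hence
\[
e_je_n\longmapsto iH_{\{j,n\}}
\]
makes $V$ a module over the even Clifford algebra, and so a representation of $G=\mathrm{Spin}(n,\C)$. It is a half-spin representation, and the compact form of $G$ acts unitarily. For even $I$ the element $e_I=\prod_{j\in I}e_j$ of $G$ acts on $V$ as a scalar multiple of $H_I$. In particular $ie_je_k$ acts as $\pm H_{\{j,k\}}$. On $\C^n$, the element $e_I$ changes the signs of the coordinates indexed by $I$.

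Consider the closed cone
\begin{equation}\label{E:cone}
\mathcal X=\{x\in V:\ Q_T(x,x)=0\ \text{ whenever }\ d_T^2>2n\}.
\end{equation}

\begin{lemma}\label{L:inv}
The cone $\mathcal X$ is invariant under $G$.
\end{lemma}

\begin{proof}
The $e_je_k$, $j<k$, are an orthonormal basis of the Lie algebra of $G$ for an invariant form. So the Casimir operator $\sum_{|I|=2}H_I\otimes H_I$ on $V\otimes V$ commutes with $G$. By (\ref{E:eigen}) and (\ref{E:k2}), $Q_T$ is an eigenvector of its transpose, with eigenvalue $(n-d_T^2)/2$. The forms $Q_T$ with $d_T^2>2n$ therefore span a sum of eigenspaces, and this is $G$-invariant.
\end{proof}

The commuting Hermitian involutions $h_k=ie_{2k-1}e_{2k}$, $1\le k\le N$, span a Cartan subalgebra.

\begin{prop}\label{P:moment}
Let $y\in\mathcal X$ be a unit vector, and put $b_k=\langle h_ky,y\rangle$. Suppose that $\langle H_Iy,y\rangle=0$ for every pair $I$ not of the form $\{2k-1,2k\}$. Then
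\[
b_1^2+\dots+b_N^2>N/4 .
\]
\end{prop}

\begin{proof}
Put $a=\sum b_k^2$ and $a'=\sum_{|I|=4}\langle H_Iy,y\rangle^2$. Let $M_2$ and $M_4$ be the mean values of $d_T^2$ and $d_T^4$ for the distribution $p_y$. Averaging (\ref{E:k2}) and (\ref{E:k4}) and using (\ref{E:bell}), we get
\begin{equation}\label{E:mom}
2a=n-M_2,\qquad 24a'=M_4-(6n-8)M_2+3n(n-2).
\end{equation}
On the support of $p_y$ we have $8\mid d_T$ and $d_T^2\le2n$. If $n\le16$, this forces $d_T=0$, so $a=N$ and we are done.

Let $n>16$, and put $h=\sum b_kh_k$. For $k\ne l$, the operator $h_kh_l$ is $\pm H_I$ with $I=\{2k-1,2k,2l-1,2l\}$. Two applications of the Cauchy--Schwarz inequality give
\[
a^2=\langle hy,y\rangle^2\le\langle h^2y,y\rangle
=a+\sum_{k\ne l}b_kb_l\langle h_kh_ly,y\rangle\le a+a\sqrt{2a'} .
\]
Hence $2a'\ge a^2-2a$; for $a\le2$ this is trivial. Substituting in (\ref{E:mom}) we find
\begin{equation}\label{E:kurt}
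M_4\ge3M_2^2+4M_2-6n .
\end{equation}
Suppose that $a\le N/4$. Then $M_2\ge3n/4$. Since $M_4\le2nM_2$, dividing (\ref{E:kurt}) by $M_2$ gives
\[
2n\ge3M_2+4-\frac{6n}{M_2}\ge\frac{9n}4-4 .
\]
This contradicts $n>16$.
\end{proof}

\section{Equivariant maps to isotropic Grassmannians}\label{S:grass}

In this section $A$ has Picard number one. Then $\Theta$ is irreducible and generates the N\'eron--Severi group. We write $\equiv$ for algebraic equivalence and $\Theta_x=\Theta+x$. We need the following case of the trisecant conjecture of Welters.

\begin{theorem}[Krichever \cite{kr10}]\label{T:kr}
Let $(A,\Theta)$ be an indecomposable principally polarized Abelian variety. Suppose that $K(x)$, $K(y)$, $K(z)$ are distinct and collinear, where $x,y,z\notin A[2]$. Then $(A,\Theta)$ is the Jacobian of a smooth curve.
\end{theorem}

\begin{prop}\label{P:grass}
Let $\varphi$ be a rational map from $A$ to the variety of isotropic $k$-planes in $\C^n$, $1\le k\le N$, such that
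\[
\varphi(z+\eta_I)=e_I\,\varphi(z)\qquad\text{for all even }I .
\]
Let $L$ be the pull-back under $\varphi$ of the Pl\"ucker line bundle.
\begin{enumerate}
\item $L\equiv4c\,\Theta$ for an integer $c\ge1$.
\item If $k\ge2$ and $c=1$, then $(A,\Theta)$ is a hyperelliptic Jacobian.
\end{enumerate}
\end{prop}

\begin{proof}
We divide the proof into three steps.

\medskip\noindent{\bf Step 1.} The map $\varphi$ is defined outside codimension two. Its Pl\"ucker coordinates $p_J$, $|J|=k$, are sections of $L$ with no common divisorial zero. Translation by $\eta_I$ multiplies $p_J$ by $(-1)^{|I\cap J|}$ and by a factor independent of $J$. This factor can have neither zeros nor poles. So the divisor of each non-zero $p_J$ is invariant under $A[2]$, and
\[
\operatorname{div}p_J=[2]^*D_J
\]
for an effective divisor $D_J\equiv c\,\Theta$. Thus $L\equiv4c\,\Theta$.

If $c=0$, then $\varphi$ is constant, and its value is invariant under all even sign changes. It is then a coordinate subspace, which is not isotropic. This proves (1).

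\medskip\noindent{\bf Step 2.} Suppose $c=1$ and $k\ge2$. Each $D_J$ is now a translate of $\Theta$. Take non-zero $p_J$ and $p_{J'}$. The function $(p_J/p_{J'})^2$ is invariant under $A[2]$, so $2D_J$ and $2D_{J'}$ are linearly equivalent. If the symmetric difference of $J$ and $J'$ has two or four elements, then $p_J/p_{J'}$ changes sign under some $\eta_I$, so it is not constant. In that case
\begin{equation}\label{E:two}
D_J\ \text{and}\ D_{J'}\ \text{differ by a translation of order exactly two.}
\end{equation}

Choose $J_0$ with $p_{J_0}\ne0$, and put the coordinates in $J_0$ first. Then $\varphi$ is the row space of a matrix $(1_k\ \,M)$ over the function field of $A$. Isotropy means $M\,{}^tM=-1_k$. So $M$ has rank $k\ge2$, and it has a non-zero $2\times2$ minor. The expansion of this minor is a Pl\"ucker relation
\begin{equation}\label{E:pl}
p_{J_0}p_{J_0'}=\pm\,p_{J_1}p_{J_1'}\pm\,p_{J_2}p_{J_2'}
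\end{equation}
with non-zero left hand side. The six index sets share $k-2$ elements. The three products correspond to the three ways of splitting four further indices into pairs.

Neither product on the right vanishes. Otherwise two sums $D_J+D_{J'}$ would be equal, contrary to (\ref{E:two}) and the irreducibility of $\Theta$. The ratios of the three products are invariant under $A[2]$, so they descend through $[2]$. The three divisors $D_{J_j}+D_{J_j'}$ therefore lie in one pencil. After a common translation this pencil lies in $|2\Theta|$, and the three divisors become
\begin{equation}\label{E:pencil}
\Theta_x+\Theta_{-x},\qquad\Theta_y+\Theta_{-y},\qquad\Theta_z+\Theta_{-z}.
\end{equation}
By (\ref{E:two}), the six points $\pm x,\pm y,\pm z$ are distinct and $y-x$ has order two. By (\ref{E:add}) with $m=0$, the points $K(x)$, $K(y)$, $K(z)$ are distinct and collinear. Theorem \ref{T:kr} shows that $(A,\Theta)$ is the Jacobian of a smooth curve $C$.

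\medskip\noindent{\bf Step 3.} Suppose that $C$ is not hyperelliptic. Let $\iota:\mathrm{Sym}^{g-1}(C)\to A$ be the Abel map, translated so that its image is $\Theta_x$. Since the divisors (\ref{E:pencil}) lie in a pencil,
\[
\iota^*\Theta_y+\iota^*\Theta_{-y}=\iota^*\Theta_z+\iota^*\Theta_{-z}.
\]
If $\iota^*\Theta_y$ were a prime divisor, it would be contained in one of the two divisors on the right. It would then equal that divisor, since the two are algebraically equivalent. This is impossible, because $\iota^*$ is injective on $\mathrm{Pic}^0$ and $y\ne\pm z$.

So $\iota^*\Theta_y$ is not prime. By Lemma \ref{L:weil}, $y-x$ is the class of $P-P'$ for two points $P,P'$ of $C$. This class has order two, so $P\ne P'$ and $2P\sim2P'$. Hence $C$ is hyperelliptic, a contradiction.
\end{proof}

\section{The first main theorem}\label{S:first}

We write weights of $G$ as vectors $\alpha\in\mathbb Q^N$, where $h_k$ acts on a vector of weight $\alpha$ by $2\alpha_k$. The weights of $\C^n$ are then the vectors $\pm\varepsilon_k$, with $\varepsilon_1,\dots,\varepsilon_N$ the standard basis. A weight $\beta$ is dominant if $\beta_1\ge\dots\ge\beta_{N-1}\ge|\beta_N|$. The moment map $\mu$ on $\PP(V)$ records the numbers $\langle H_Iy,y\rangle$, $|I|=2$, for a unit vector $y$. Thus $\mu(y)=\beta$ means that $\langle h_ky,y\rangle=2\beta_k$ for all $k$, and that the remaining numbers vanish.

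We recall the stratification by instability in the form that we need. It is due to Kempf \cite{ke78}, Kirwan \cite[Sections 12 and 13]{ki84} and Ness \cite{ne84}.

\begin{theorem}\label{T:kn}
There is a finite partition of $\PP(V)$ into $G$-invariant locally closed subvarieties $S_\beta$, indexed by rational dominant weights $\beta$, with the following properties.
\begin{enumerate}
\item The closure of each orbit in $S_\beta$ contains a point $y$ with $\mu(y)=\beta$.
\item Let $\beta\ne0$, and let $\mathsf P$ be the standard parabolic subgroup defined by $\beta$. Let $Y\subset V$ be the sum of the weight spaces with $\alpha\cdot\beta\ge\beta\cdot\beta$; it is stable under $\mathsf P$. Let $Y^{ss}\subset\PP(Y)$ be the set of points at which some polynomial $f$ on $Y$ is non-zero, where $f$ is homogeneous of a degree $r>0$ and
\begin{equation}\label{E:semi}
f(py)=(r\beta)(p)\,f(y)\qquad(p\in\mathsf P).
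\end{equation}
Then $G\times_{\mathsf P}Y^{ss}\to S_\beta$ is an isomorphism.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{T:van}
Let $(A,\Theta)$ be a principally polarized Abelian variety of dimension $g\ge3$ and Picard number one. Suppose that, for some fundamental system,
\[
\theta_T(0)=0\quad\text{whenever}\quad\big|\,|T|-(g+1)\,\big|>\sqrt{g+1}.
\]
Then $(A,\Theta)$ is the Jacobian of a hyperelliptic curve.
\end{theorem}

\begin{proof}
The condition on $T$ says that $d_T^2>2n$. By (\ref{E:add}),
\[
Q_T\big(K(z),K(z)\big)=\theta_T(0)\,\theta_T(2z).
\]
So the whole Kummer variety lies in $\PP(\mathcal X)$, where $\mathcal X$ is the cone (\ref{E:cone}). Let $S_\beta$ be the stratum that contains $K(z)$ for general $z$.

\medskip\noindent{\bf Step 1.} By Lemma \ref{L:inv} and Theorem \ref{T:kn}(1), there is a unit vector $y\in\mathcal X$ with $\mu(y)=\beta$. Put $b=2\beta$. Proposition \ref{P:moment} gives
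\begin{equation}\label{E:lower}
b_1^2+\dots+b_N^2>N/4 .
\end{equation}
In particular $\beta\ne0$.

\medskip\noindent{\bf Step 2.} Compose $K$ with the projection $S_\beta\to G/\mathsf P$ given by Theorem \ref{T:kn}(2). This is a rational map $\varphi$ from $A$ to $G/\mathsf P$. By (\ref{E:equiv}),
\begin{equation}\label{E:phi}
\varphi(z+\eta_I)=e_I\,\varphi(z).
\end{equation}
It is defined on an open set $A'$ whose complement has codimension at least two. The pair $(\varphi,K)$ maps $A'$ into the closed subvariety $G\times_{\mathsf P}\PP(Y)$ of $G/\mathsf P\times\PP(V)$.

Choose $z_0$ with $K(z_0)\in S_\beta$, and write $K(z_0)=\gamma_0y_0$ with $\gamma_0\in G$ and $y_0\in Y^{ss}$. Choose $f$ as in (\ref{E:semi}) with $f(y_0)\ne0$. Replacing $f$ by a power, we may take its degree $r$ as divisible as we wish. Let $\xi$ be a highest weight vector in the irreducible representation of highest weight $r\beta$. Let $\mathcal L$ be the ample line bundle on $G/\mathsf P$ whose dual has fibre $\C\gamma\xi$ at $\gamma\mathsf P$. By (\ref{E:semi}), the rule
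\[
(\gamma,y)\longmapsto f(y)\,\gamma\xi
\]
is well defined on $G\times_{\mathsf P}Y$. It gives a section of $\mathcal O(r)\otimes\mathcal L^{-1}$ on $G\times_{\mathsf P}\PP(Y)$. The pull-back of this section to $A'$ is non-zero at $z_0$, and it extends to $A$. Hence
\begin{equation}\label{E:eff}
2r\,\Theta-\varphi^*\mathcal L\quad\text{is effective.}
\end{equation}

\medskip\noindent{\bf Step 3.} For $k\le N-2$, let $\varpi_k=\varepsilon_1+\dots+\varepsilon_k$. This is the weight of the Pl\"ucker bundle on the variety of isotropic $k$-planes. The Pl\"ucker bundles on the two families of isotropic $N$-planes have weights
\[
\varpi_{N-1}=\varepsilon_1+\dots+\varepsilon_{N-1}-\varepsilon_N,\qquad
\varpi_N=\varepsilon_1+\dots+\varepsilon_N .
\]
We have $\beta=\sum t_k\varpi_k$, where
\[
t_k=\beta_k-\beta_{k+1}\ \ (k\le N-2),\quad
t_{N-1}=\tfrac12(\beta_{N-1}-\beta_N),\quad t_N=\tfrac12(\beta_{N-1}+\beta_N).
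\]
These coefficients are non-negative, and $t_2+\dots+t_N=\beta_2$.

For each $k$ with $t_k>0$, the variety $G/\mathsf P$ maps equivariantly onto the corresponding variety of isotropic planes. By (\ref{E:phi}), the composite with $\varphi$ is a map of the kind treated in Proposition \ref{P:grass}. Let $c_k$ be its invariant $c$. Then $\varphi^*\mathcal L\equiv4r\big(\sum t_kc_k\big)\Theta$, and (\ref{E:eff}) gives
\[
2\sum_{t_k>0}t_kc_k\le1 .
\]

Suppose that $(A,\Theta)$ is not a hyperelliptic Jacobian. Proposition \ref{P:grass} gives $c_1\ge1$, and $c_k\ge2$ for $k\ge2$. Hence $2(\beta_1-\beta_2)+4\beta_2\le1$, that is,
\[
b_1+b_2\le1 .
\]
In particular $0\le b_2\le\frac12$, and
\[
b_1^2+\dots+b_N^2\le(1-b_2)^2+(N-1)\,b_2^2 .
\]
The right hand side is convex in $b_2$, and takes the values $1$ and $N/4$ at $b_2=0$ and $b_2=\frac12$. Since $N\ge4$, it is at most $N/4$. This contradicts (\ref{E:lower}).
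\end{proof}

\begin{remark}
For a hyperelliptic Jacobian with its natural fundamental system, every $K(z)$ is a pure spinor \cite{vg88}. Then $\varphi$ takes values in one family of isotropic $N$-planes, with $t=\frac12$ and $c=1$, and the class in (\ref{E:eff}) is zero.
\end{remark}

\section{The second main theorem}\label{S:second}

We use the classification of irreducible groups generated by transvections over $\F_2$.

\begin{theorem}[McLaughlin \cite{mc69}]\label{T:mc}
For $g\ge3$, an irreducible subgroup of $\mathrm{Sp}(2g,\F_2)$ generated by transvections is one of the following:
\begin{enumerate}
\item the whole group, or the orthogonal group of an odd characteristic;
\item the orthogonal group of an even characteristic;
\item the group $\mathfrak S_{2g+2}$ permuting the indices of a fundamental system, or its subgroup $\mathfrak S_{2g+1}$.
\end{enumerate}
\end{theorem}

In case (3) the transvections of the group are its transpositions. For $g=3$ the group in (2) is $\mathfrak S_8$, and we count it under (3).

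\begin{theorem}\label{T:gap}
Consider a Lefschetz family of principally polarized Abelian varieties of dimension $g\ge3$, over a complete curve or a weighted affine space. Let $\rho$ be its slope, and let $\rho_g$ be given by {\rm(\ref{E:rho})}.
\begin{enumerate}
\item $\rho\le8+4/g$.
\item If $\rho>\rho_g$, then the general member of the family is the Jacobian of a hyperelliptic curve.
\end{enumerate}
If $\overline\Gamma$ is of type {\rm(3)} in Theorem \ref{T:mc}, the conclusion of {\rm(2)} already holds when $\rho>8$.
\end{theorem}

\begin{proof}
By Lemma \ref{L:irr}, Theorem \ref{T:mc} applies to $\overline\Gamma$. Note that $\rho_g<8+4/g$. There are $2^{g-1}(2^g+1)$ even characteristics, and for each $v\ne0$ exactly $2^{2g-2}$ of them have $q_m(v)=1$. By the count in the proof of Lemma \ref{L:prod}, $\frac12(1-e(m))$ is the proportion of the orbit of $m$ taking the value $1$ at a given $v\in\Delta$. In each case below we find a non-vanishing theta constant with $e(m)<1$, so that $\deg\lambda>0$.

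\medskip\noindent{\bf Case 1.} The group $\overline\Gamma$ is symplectic, or is the orthogonal group of an odd form $q_0$. In both cases it is transitive on the even characteristics. In the second case this follows from Witt's theorem, because the even forms are obtained by adding to $q_0$ the pairing with a vector $w$ such that $q_0(w)=1$. For every even $m$ we therefore have
\[
\tfrac12\big(1-e(m)\big)=\frac{2^{g-1}}{2^g+1}.
\]
Some even theta constant is non-zero. Lemma \ref{L:prod} gives $\rho\le8+2^{3-g}\le\rho_g$.

\medskip\noindent{\bf Case 2.} The group $\overline\Gamma$ is the orthogonal group of an even form $q_0$, and $g\ge4$. By Witt's theorem the even characteristics other than $q_0$ form one orbit, of size $(2^g-1)(2^{g-1}+1)$. By Remark \ref{R:two}, some $m$ in this orbit has $\theta[m](0)\ne0$. The transvection along $v\in\Delta$ preserves $q_0$, so $q_0(v)=1$. Thus $2^{2g-2}-1$ members of the orbit take the value $1$ at $v$, and
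\[
\tfrac12\big(1-e(m)\big)=\frac{2^{g-1}-1}{2^g-1}.
\]
Lemma \ref{L:prod} gives $\rho\le8(2^g-1)/(2^g-2)=\rho_g$.

\medskip\noindent{\bf Case 3.} There is a fundamental system for which $\Delta$ consists of all pairs in $\{1,\dots,n'\}$, where $n'=n$ or $n'=n-1$. For a characteristic $T$, put $d'_T=\epsilon_1+\dots+\epsilon_{n'}$. As in (\ref{E:k2}),
\[
e(T)=\frac{n'-(d'_T)^2}{n'(n'-1)} .
\]
If $n'=n-1$, then $d'_T$ is odd. So for both values of $n'$ we have $e(T)\le1/(2g+1)$. Lemma \ref{L:prod}, applied to any non-vanishing theta constant, gives $\rho\le8+4/g$.

Now suppose $\rho>8$, and let $\theta_T(0)$ be a theta constant that does not vanish identically. Lemma \ref{L:prod} forces $e(T)>0$, that is, $(d'_T)^2<n'$. If $n'=n$, then $d_T^2<n$. If $n'=n-1$, then
\[
d_T^2=(d'_T+\epsilon_n)^2\le2(d'_T)^2+2<2n .
\]
Hence $\theta_T(0)$ vanishes identically whenever $d_T^2>2n$. A very general fibre has Picard number one by Lemma \ref{L:irr}, so it is a hyperelliptic Jacobian by Theorem \ref{T:van}. The hyperelliptic Jacobians form a constructible subset of the moduli space, so the same holds for a general fibre.
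\end{proof}

\section{Trigonal curves of genus three, four and six}\label{S:trig}

Let $r,s\ge2$ be coprime, and consider the curves $f(x,y)=0$, where
\[
f(x,y)=y^r-x^s+\sum_{ir+js<rs}\mu_{ij}\,x^iy^j .
\]
Give $\mu_{ij}$ the weight $rs-ir-js$; this is opposite in sign to the convention of \cite{eemop}. The genus is $g=\frac12(r-1)(s-1)$. The weights $w_j$ of the standard differentials of the first kind are the Weierstrass gaps at infinity \cite{bel99}, and their sum is
\[
\deg\lambda=\tfrac1{12}(r-1)(s-1)(2rs-r-s-1).
\]

The singular curves form an irreducible hypersurface $D$ in the space of the $\mu_{ij}$. The critical scheme of $f$ is finite of degree $2g$ over this space. For general coefficients the critical points are non-degenerate and have distinct critical values. So $D$ is monic of degree $2g$ in $\mu_{00}$, and $\deg D=2g\,rs$. A general singular member is irreducible with one node, which gives L1. Condition L2 holds because $D$ is irreducible. The $2g$ vanishing cycles form a basis of the homology \cite[Part I]{agv88}, which gives L3. The Jacobians therefore form a Lefschetz family, of slope
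\[
\rho=\frac{12\,rs}{2rs-r-s-1}.
\]
We list the cases of interest.
\[
\begin{array}{c|c|c|c|c}
(r,s)&g&\deg D&\deg\lambda&\rho\\ \hline
(2,2g+1)&g&4g(2g+1)&g^2&8+4/g\\
(3,4)&3&72&8&9=\rho_3\\
(3,5)&4&120&14&60/7=\rho_4\\
(3,7)&6&252&31&252/31=\rho_6
\end{array}
\]
A curve of genus at least three with a map of degree three to $\PP^1$ is not hyperelliptic. This gives the following.

\begin{cor}
The bound in Theorem \ref{T:gap}{\rm(1)} is attained for every $g\ge3$. The threshold in Theorem \ref{T:gap}{\rm(2)} cannot be lowered for $g=3,4,6$. The largest slope of a Lefschetz family of dimension at least three whose general member is not a hyperelliptic Jacobian is $9$, and it is attained by the $(3,4)$-curve.
\end{cor}

At the threshold, Lemma \ref{L:prod} becomes an identity like Jacobi's.

\begin{cor}
For the $(3,4)$-, $(3,5)$- and $(3,7)$-curves there is a monodromy orbit $O$ of even characteristics, and a constant $c\ne0$, such that
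\[
\prod_{m\in O}\theta[m](0)^8=c\,\det(\omega')^{4|O|}\,D^{\,l}.
\]
The pair $(|O|,l)$ is $(36,16)$, $(135,63)$ and $(2079,1023)$, respectively.
\end{cor}

\begin{proof}
These families are not hyperelliptic and have $\rho>8$, so they do not fall under Case 3 of the proof of Theorem \ref{T:gap}. The first therefore falls under Case 1. The other two have $\rho>8+2^{3-g}$, so they fall under Case 2. In each case $l\deg D=4|O|\deg\lambda$. The quotient of the non-zero polynomial (\ref{E:F}) by $D^l$ has weight zero, and so is constant.
\end{proof}

\begin{remark}
The first of these identities is Klein's formula for plane quartics \cite{kl90}, restricted to the $(3,4)$-curve.
\end{remark}

\setcounter{section}{1}
\setcounter{theorem}{0}
\setcounter{equation}{0}
\renewcommand{\thesection}{\Alph{section}}
\section*{Appendix A: Intersections of theta divisors on a Jacobian}

The following lemma is a special case of a theorem of Weil \cite{we57}. We include a short proof for Picard number one.

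\begin{lemma}\label{L:weil}
Let $C$ be a non-hyperelliptic curve of genus $g\ge3$ whose Jacobian $J$ has Picard number one. Let $\iota:\mathrm{Sym}^{g-1}(C)\to\mathrm{Pic}^{g-1}(C)$ be the Abel map, with image $W$, and let $0\ne a\in J$. If $\iota^*(W+a)$ is not a prime divisor, then $a$ is the class of $P-P'$ for some $P,P'\in C$.
\end{lemma}

\begin{proof}
Let $\theta$ be the pull-back of the polarization, and let $x$ be the ample class of the divisor $X_P=P+\mathrm{Sym}^{g-2}(C)$. By \cite{ma62}, the group $H^2(\mathrm{Sym}^{g-1}(C),\Z)$ is $H^2(J,\Z)\oplus\Z x$, and
\[
x^{g-1-j}\theta^j=\frac{g!}{(g-j)!}.
\]
So the N\'eron--Severi group of the symmetric product is $\Z\theta\oplus\Z x$. By Martens' theorem \cite[Ch.~IV]{acgh}, $\iota$ contracts no divisor. Every non-zero effective divisor therefore has positive intersection with both $\theta^{g-2}$ and $x^{g-2}$.

Write $\iota^*(W+a)=D_1+D_2$, with $D_1$ and $D_2$ effective and non-zero. Their classes are $k\theta+lx$ and $(1-k)\theta-lx$ for some integers $k,l$. The positivity just noted gives
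\[
0<k+\tfrac12l<1,\qquad 0<gk+l<g .
\]
Thus $2k+l=1$ and $0<(g-2)k+1<g$, so $k$ is $0$ or $1$. One of the two divisors therefore has class $x$.

A line bundle of class $x$ is the symmetrization of a line bundle $M$ of degree one on $C$, and its space of sections is $\mathrm{Sym}^{g-1}H^0(C,M)$. So the divisor of class $x$ is $X_P$ for some $P$. Let $M'$ be the line bundle of class $P-a$. The inclusion $X_P\subset\iota^*(W+a)$ says that $h^0(M'(Z))>0$ for every effective divisor $Z$ of degree $g-2$. If $h^0(M')=0$, then $h^1(M')=g-2$, and a general $Z$ gives $h^1(M'(Z))=h^0(M'(Z))=0$. This is a contradiction, so $M'=\mathcal O(P')$ for some $P'$.
\end{proof}

\end{document}
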